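\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,mathptmx}

\def\norm#1{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\newcommand{\vol}{\mathop{\rm vol}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\sech}{\mathop{\rm sech}}
\newcommand{\QED}{\rule{.1in}{.1in}}

\newtheorem{DE}{Definition}[section]
\newtheorem{FA}[DE]{Fact}
\newtheorem{LE}[DE]{Lemma}
\newtheorem{THM}[DE]{Theorem}
\newtheorem{CO}[DE]{Corollary}

\begin{document}

\begin{center}
\Large {\bf A note on computing volumes of intersections of quadrics\\ and of general semi-algebraic sets}

\vskip 0.1cm

\normalsize Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
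Optimization subject to a fixed number of quadratic constraints, one of them ellipsoidal, is known to be solvable in polynomial time. We prove the corresponding result for volume. If a subset of a given ball in $\R^n$ is defined by $k$ quadratic inequalities, convex or not, then $p$ significant bits of its volume can be computed deterministically in time $(n+k)^{O(k)}$ times a fixed polynomial in $p$ and the size of the data. The proof homogenizes the system, as in Bienstock's algorithm for the CDT problem, and ends with a volume computation in dimension $k+1$. To carry out that computation we show that the volume of any bounded set defined by $s$ polynomials of degree $d$ in $\R^n$ can be found in time $(nsd)^{O(n)}$ times a fixed polynomial in $p$ and the size of the data. The earlier singly exponential bound for this problem depends on a conjecture and covers only the algebraic part of the computation. Our bounds are unconditional and hold in the bit model.
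\end{abstract}

\section{Introduction}\label{intro}

The volume of an ellipsoid in $\R^n$ is given by a determinant, so $p$ bits of it can be found in time polynomial in $p$ and the size of the data. With many constraints the same task is \#P-hard, even for polytopes \cite{DF}. The volume of a convex body can be estimated by random walks \cite{DFK}, at a cost exponential in $p$. For general semi-algebraic sets, sampling \cite{koiran} and moment relaxations \cite{HLS} reach additive error $2^{-p}$, again with bounds at least exponential in $p$. The volume of such a set can be doubly exponentially small in $n$, so these bounds are at least doubly exponential even for the first significant digit. In contrast, emptiness and connectivity have long been decidable in singly exponential time; see the survey \cite{basu}.

The work closest to ours is that of Lairez, Mezzarobba and Safey El Din \cite{LMS}, who compute volumes by solving Picard--Fuchs differential equations numerically. For a {\em fixed} set their running time is nearly linear in $p$. As for the dependence on the set, they show that the arithmetic cost of their algebraic subroutines is singly exponential in $n$, assuming a conjecture of Dimca. That bound does not include the numerical solution of the equations. This part is a real difficulty: the solutions of a linear differential equation with $\tau$-bit coefficients can grow by a factor $\exp(2^\tau)$ across a unit interval. To our knowledge it has remained open whether volumes can be computed in time singly exponential in $n$ and polynomial in $p$.

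Another body of work concerns sets defined by a fixed number $k$ of quadratics in many variables. Barvinok \cite{barvinok} gave a polynomial-time feasibility test for homogeneous equations, and Grigoriev and Pasechnik \cite{GP} compute sample points in time $n^{O(k)}$. The Betti numbers are also computable in polynomial time; see \cite{BPaR}. Bienstock \cite{bienstock} obtained a polynomial-time algorithm for optimization, and in particular for the CDT problem of minimizing a quadratic over the intersection of two ellipsoids. His method is to homogenize the constraints so that Barvinok's test applies, to accept an exponentially small error, and to recover a solution by fixing one coordinate at a time. Less is known about measuring these sets. Fourier inversion is the classical numerical tool \cite{imhof}, \cite{shephard}. De, Diakonikolas and Servedio \cite{DDS} approximate the Gaussian measure deterministically, in polynomial time when $k$ and the additive error are both constant. We know of no earlier algorithm that is polynomial in $p$ and the size of the data, even for the intersection of two ellipsoids.

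This note settles both questions. We use the following terms.

\begin{DE}
\begin{itemize}
\item[(a)] A set $S\subseteq\R^n$ is of {\bf type} $(n,s,d,\tau)$ if it lies in the ball of radius $2^\tau$ about the origin and is given by a Boolean formula, of length at most $\tau$, in the signs of $s$ polynomials of degree at most $d$ whose coefficients are integers of at most $\tau$ bits.
\item[(b)] A rational $V$ is a {\bf $p$-estimate} of a real number $v$ if $|V-v|\le 2^{-p}$. It is a {\bf relative $p$-estimate} if $|V-v|\le 2^{-p}|v|$.
\end{itemize}
\end{DE}

\begin{THM}\label{main}
There is a deterministic algorithm that, given $p \ge 1$ and a set $S$ of type $(n,k,2,\tau)$, computes a relative $p$-estimate of $\vol S$ in time $(n+k)^{O(k)}(\tau+p)^{O(1)}$.
\end{THM}

We prove this along the lines of \cite{bienstock}. Homogenization turns the volume, up to an exponentially small error, into the solid angle of a cone bounded by $k$ quadratic forms. That angle depends only on the determinant of the pencil of the forms, and so is an integral in $k$ variables. The role of the feasibility test is then taken by our second result.

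\begin{THM}\label{general}
There is a deterministic algorithm that, given $p \ge 1$ and a set $S$ of type $(n,s,d,\tau)$, computes a relative $p$-estimate of $\vol S$ in time $(nsd)^{O(n)}(\tau+p)^{O(1)}$.
\end{THM}

Time is counted in bit operations, and all implied constants are absolute. Theorem \ref{general} covers every bounded semi-algebraic set, since the condition on the radius holds once $\tau$ is multiplied by $(nsd)^{O(n)}$ \cite{BPR}. For an intersection of ellipsoids, a polynomial increase in $\tau$ suffices. We do not optimize the exponent of $p$, and for a fixed set the method of \cite{LMS} remains faster as $p\to\infty$. As corollaries we obtain, for fixed $k$, polynomial-time algorithms for Gaussian measure and for nearly uniform sampling.

To prove Theorem \ref{general} we reduce it to integrals of rational functions. We evaluate these by deforming the denominator to a Fermat form, as Sert\"oz \cite{sertoz} does for periods and Lauder \cite{lauder} does for zeta functions. The differential equation comes from Griffiths--Dwork reduction (see \cite{BLS} for its arithmetic cost), and we solve it by Taylor steps as in \cite{chud}. The main new step is Lemma \ref{stable}, which bounds the number of bits lost in each step. It applies the curvature estimate of Griffiths and Schmid \cite{GS} to the solutions that come from cohomology classes, and the algorithm is arranged to meet only those solutions.

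The proofs occupy Section \ref{construction}. We assume $n\ge2$; a set on the line can be multiplied by a unit interval.

\section{The construction}\label{construction}

We first prove both theorems with $p$-estimates in place of relative ones, and call these their {\em additive forms}. Section \ref{quadrics} reduces Theorem \ref{main} to Theorem \ref{general}. Section \ref{reduce} reduces Theorem \ref{general} to integrals of rational functions over a sphere, and Section \ref{periods} evaluates those integrals. Section \ref{explicit} passes to relative error and shows how to produce random points of the set.

\begin{FA}[{\cite[Chapter 13]{BPR}}]\label{signs}
Given $s$ integer polynomials on $\R^n$ of degree at most $d$ and bit size at most $\tau$, the sign vectors that they realize number at most $(2sd)^{O(n)}$ and can be listed in time $(nsd)^{O(n)}\tau^{O(1)}$. Each realized vector in $\{-1,1\}^s$ is attained at a rational point of bit size $(nsd)^{O(n)}\tau$.
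\end{FA}

We always discard polynomials that vanish identically. Then only sign vectors in $\{-1,1\}^s$ affect the volume. We also need a standard estimate.

\begin{LE}\label{small}
Let $f\ne0$ be an integer polynomial of degree at most $e$, and let $y$ have independent coordinates with densities at most $1/2$. Then $\Pr[\,|f(y)|<\eta^e\,]\le e\eta$ for $0<\eta<1$.
\end{LE}
\noindent {\em Proof.} We use induction on the number of variables; constants are trivial. Let $f$ have degree $a$ in $y_1$, with leading coefficient $g$. Except with probability $(e-a)\eta$ we have $|g|\ge\eta^{e-a}$. Fix the other variables so that this holds. Then $f=g\prod_{j=1}^a(y_1-\zeta_j)$, and each $|y_1-\zeta_j|$ is less than $\eta$ with probability at most $\eta$. \QED

\subsection{Sets defined by quadratic inequalities}\label{quadrics}

Let $S$ be of type $(n,k,2,\tau)$, defined by the quadratics $q_1,\ldots,q_k$. The result of this section is the following.

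\begin{THM}\label{first}
The additive form of Theorem \ref{general} implies the additive form of Theorem \ref{main}.
\end{THM}

We begin with the homogeneous case. Put $N=n+1$, and let $(y_0,y)\in\R\times\R^n$ be a standard Gaussian vector.

\begin{LE}\label{angle}
Assume the additive form of Theorem \ref{general}. If $Y_1,\ldots,Y_k$ are nonzero quadratic forms in $(y_0,y)$ with $\tau$-bit integer coefficients, then a $p$-estimate of $\mathbb{E}\prod_i\sgn Y_i$ can be computed in time $(n+k)^{O(k)}(\tau+p)^{O(1)}$.
\end{LE}
\noindent {\em Proof.} For an integer $T>1$ let
$$\psi(t)\ =\ \frac1{\pi\ii}\int_{1/T\le|\lambda|\le T}e^{\ii\lambda t}\,\frac{d\lambda}{\lambda}\ =\ \frac2\pi\int_{t/T}^{tT}\frac{\sin u}{u}\,du .$$
Then $|\psi|\le2$ and $|\psi(t)-\sgn t|\le 2/(T|t|)+|t|/T$. By Lemma \ref{small}, $|Y_i|<T^{-1/2}$ with probability at most $2T^{-1/4}$. Also $\mathbb{E}|Y_i|\le N^22^\tau$. Hence for a suitable $T$ with $\log T=O(n+k+\tau+p)$, the required expectation is within $2^{-p-1}$ of
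\begin{equation}\label{fourier}
\mathbb{E}\prod_i\psi(Y_i)\ =\ \frac1{(\pi\ii)^k}\int_\Lambda\frac{\varphi(\lambda)}{\lambda_1\cdots\lambda_k}\,d\lambda ,
\end{equation}
where $\Lambda=\{\lambda\in\R^k: 1/T\le|\lambda_i|\le T \mbox{ for all } i\}$ and $\varphi(\lambda)=\mathbb{E}\exp(\ii\sum\lambda_iY_i)$.

Let $M(\lambda)$ be the Hessian matrix of $\sum\lambda_iY_i$, with eigenvalues $\mu_1,\ldots,\mu_N$. Diagonalizing gives $\varphi=\prod_j(1-\ii\mu_j)^{-1/2}$, with principal square roots. Write $\det(I-\ii M(\lambda))=a+\ii b$, where $a,b\in\Z[\lambda]$, and put $\varrho=\sqrt{a^2+b^2}\ge1$. From $\varphi^2=(a-\ii b)/\varrho^2$ we get
\begin{equation}\label{parts}
(\re\varphi)^2=\frac{\varrho+a}{2\varrho^2},\qquad(\im\varphi)^2=\frac{\varrho-a}{2\varrho^2},\qquad 2\,\re\varphi\,\im\varphi=-\frac b{\varrho^2}.
\end{equation}

Next we determine the signs of $\re\varphi$ and $\im\varphi$. The points $j/N$ with $j\in\Z$, $|j|\le N^2$, cut the real line into intervals on each of which $\arctan$ varies by at most $1/N$. Descartes' rule is exact for real-rooted polynomials. So the number of eigenvalues in each interval can be read from the signs of the coefficients of the characteristic polynomials of the matrices $M(\lambda)-(j/N)I$. These coefficients are $O(N^3)$ polynomials in $\lambda$ of degree at most $N$. Their signs confine $\arg\varphi=\frac12\sum_j\arctan\mu_j$ to an interval of length $1/2$. On that interval the sine or the cosine is bounded away from zero. This gives one of the two signs, and the last identity in (\ref{parts}) gives the other.

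Since (\ref{fourier}) is real, we only need to integrate $w/(\lambda_1\cdots\lambda_k)$, where $w=\re\varphi$ for even $k$ and $w=\im\varphi$ for odd $k$. The integral equals $\vol S_+-\vol S_-$, where
$$S_\pm\ =\ \{\,(\lambda,u)\in\Lambda\times\R\ :\ \pm\, w\,\lambda_1\cdots\lambda_k>0,\ \ u>0,\ \ (u\lambda_1\cdots\lambda_k)^2\le w^2\,\}.$$
Let $G=2(a^2+b^2)(u\lambda_1\cdots\lambda_k)^2-(-1)^ka$. By (\ref{parts}) the last inequality says $G\le\varrho$; that is, $G\le0$ or $G^2\le a^2+b^2$. Thus membership in $S_\pm$ is decided in polynomial time from the signs of $O(n^3+k)$ polynomials of degree $O(n+k)$ in $k+1$ variables. Fact \ref{signs} converts this rule to a formula of length $(n+k)^{O(k)}$. Finally, $u\le T^k$ on $S_\pm$. So Theorem \ref{general}, in dimension $k+1$, estimates both volumes within the stated time. \QED\\

\noindent {\em Proof of Theorem \ref{first}.} Let $\kappa$ be a large power of two, and homogenize the constraints as
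$$Y_i(y_0,y)\ =\ y_0^2\,q_i(\kappa y/y_0),\qquad1\le i\le k.$$
The vector $y/y_0$ has density $c_n(1+\norm z^2)^{-N/2}$, where $c_n=\Gamma(N/2)\pi^{-N/2}$. Therefore
$$\frac{\kappa^n}{c_n}\,\Pr[\,\kappa y/y_0\in S\,]\ =\ \int_S\left(1+\norm x^2/\kappa^2\right)^{-N/2}dx .$$
The integrand lies between $1-N4^\tau/\kappa^2$ and $1$, and $\vol S\le2^{n(\tau+1)}$. So with $\log\kappa=O(n\tau+p)$ the integral is within $2^{-p-1}$ of $\vol S$, and we need $O(n\log\kappa)$ bits of the probability. Almost surely, the event is a Boolean function of the signs of the $Y_i$. Its multilinear expansion has at most $2^k$ terms, with coefficients in $[-1,1]$. Apply Lemma \ref{angle} to each nonconstant term. \QED

\subsection{Reducing volumes to rational integrals}\label{reduce}

Let $d\sigma$ be surface measure on the unit sphere $\mathbb S^m\subset\R^{m+1}$. Here we derive the additive form of Theorem \ref{general} from the next result, which is proved in Section \ref{periods}.

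\begin{THM}\label{rational}
Let $m\ge3$ be odd and let $D\ge m+1$ be even. Let $P,Q\in\Z[x_0,\ldots,x_m]$ be forms of degrees $D-m-1$ and $D$, with $\tau$-bit coefficients, such that $Q\ge1$ on $\mathbb S^m$. Then a $p$-estimate of $\int_{\mathbb S^m}(P/Q)\,d\sigma$ can be computed in time $D^{O(m)}(\tau+p)^{O(1)}$.
\end{THM}

The degrees that we pass to this theorem must not grow with $p$, and we cannot afford $2^s$ integrals. Two known devices deal with this. The first underlies sign determination in the style of Ben-Or, Kozen and Reif \cite{BKR}, \cite{BPR}. The second is Newman's approximation of the sign function \cite{newman}, in the partial fraction form given by the trapezoidal rule \cite{stenger}.

\begin{LE}\label{short}
Let $\Sigma\subseteq\{-1,1\}^s$ have $N$ elements. Any function $\Sigma\to\{0,1\}$ can be written, in time polynomial in $N$ and $s$, as a sum of at most $N^2$ terms $c\prod_{j\in J}\xi_j$, where $\xi\in\Sigma$ is the variable, $c\in\Q$, $|c|\le2^N$ and $|J|\le\log_2N$.
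\end{LE}
\noindent {\em Proof.} Split $\Sigma$ by a nonconstant coordinate, keep the smaller part, and continue until one vector $\xi^1$ is left. It is distinguished from the others by a set $J_1$ of at most $\log_2N$ coordinates. Remove it and repeat, obtaining $\xi^i$ and $J_i$ for $1\le i\le N$. The function $\chi_i(\xi)=\prod_{j\in J_i}(1+\xi^i_j\xi_j)/2$ equals $1$ at $\xi^i$ and $0$ at $\xi^l$ for $l>i$. So $(\chi_i(\xi^l))$ is a unitriangular $0/1$ matrix, and the given function is a combination of the $\chi_i$ with integer coefficients of modulus at most $2^N$. Each $\chi_i$ expands into at most $N$ terms. \QED

\begin{LE}\label{sign}
Let $L\ge1$ be an integer, $\beta=1+1/L$ and $h=\ln\beta$. The function
$$r(t)\ =\ \frac{2h}{\pi}\sum_{|j|\le8L^2}\frac{\beta^jt}{t^2+\beta^{2j}}$$
satisfies $|r|\le2$ on $\R$, and $|r(t)-\sgn t|\le2^{-L}$ for $2^{-L}\le|t|\le2^L$.
\end{LE}
\noindent {\em Proof.} Since $r$ is odd we may take $t=e^a$. The $j$-th term of $r$ is then $(h/\pi)\sech(jh-a)>0$. By Poisson summation, the sum over all $j\in\Z$ equals $1+2\sum_{l\ge1}\sech(\pi^2l/h)\cos(2\pi la/h)$. As $1/(2L)\le h\le1/L$, this is within $5e^{-\pi^2L}$ of $1$. If $|a|\le L$, the omitted terms total at most $(4/\pi)e^{L-8L^2h}\le2e^{-3L}$. \QED\\

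\noindent {\em Proof of Theorem \ref{general}, additive form.} Scale $S$ into the ball of radius $1/2$. If $n$ is odd, multiply it by $[-1/2,1/2]$. So we may assume that $n$ is even and that $S$ lies in the unit ball $\mathbb B$. List the realized vectors in $\{-1,1\}^s$, and apply Lemma \ref{short} to the formula defining $S$. It remains to find $p'$-estimates, with $p'=p+(2sd)^{O(n)}$, of $(2sd)^{O(n)}$ integrals $\int_{\mathbb B}\sgn f$. Each $f$ is a product of input polynomials, of degree at most $e=O(nd\log(2sd))$.

Choose $L$ so that $|f|\le2^L$ on $\mathbb B$. Lemma \ref{small}, applied on $[-1,1]^n$, and Lemma \ref{sign} give
$$\int_{\mathbb B}|\sgn f-r(f)|\ \le\ 2^n\left(2^{-L}+3e\,2^{-L/e}\right).$$
This is below $2^{-p'-1}$ for some $L$ polynomial in $n,e,\tau$ and $p'$. We are left with $O(L^2)$ integrals $\int_{\mathbb B}g$, where $g=bf/(f^2+b^2)$ and $b>0$ is a rational of bit size $L^{O(1)}$.

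Put $m=n+1$, and regard $g$ as a function on $\R^{n+2}$ that ignores two coordinates. By Archimedes' formula, $\int_{\mathbb S^m}g\,d\sigma=2\pi\int_{\mathbb B}g$. We may replace $g$ by
$$\frac{g(x)+g(-x)}2\ =\ \frac{P_0(x)}{Q_0(x)},\qquad Q_0(x)=(f(x)^2+b^2)(f(-x)^2+b^2)\ \ge\ b^4 .$$
All terms of $P_0$ and $Q_0$ have even degree at most $4e$. Let $D=4e+m+1$, which is even. Multiplying the terms by powers of $\norm x^2$ gives forms of degrees $D-m-1$ and $D$ with the same values on the sphere. Multiply both by an integer that clears denominators and exceeds $b^{-4}$. Theorem \ref{rational} now applies, and $D^{O(m)}=(nsd)^{O(n)}$. \QED

\subsection{Evaluating rational integrals}\label{periods}

We now prove Theorem \ref{rational}. Put $W=D^m(\tau+p)$, so that the goal is time $W^{O(1)}$. Let $\mathcal S_l$ be the space of complex forms of degree $lD-m-1$ in $x_0,\ldots,x_m$, and let
$$\mathcal S=\mathcal S_1\oplus\cdots\oplus\mathcal S_m,\qquad\nu=\dim\mathcal S+\dim\mathcal S_{m+1}\ \le\ \binom{(m+1)(D+1)}{m+1}\ =\ D^{O(m)}.$$
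We identify a linear functional on $\mathcal S$ with the vector of its values on monomials, and write $|\cdot|$ for the Euclidean norm of this vector.

Consider the pencil $Q_z=(1-z)Q+z\sum_ix_i^D$, and put $\dot Q=\partial Q_z/\partial z$. In the strip $0\le\re z\le1$ we have $\re Q_z\ge(m+1)^{-D}$ on $\mathbb S^m$. For $A\in\mathcal S_l$ define
\begin{equation}\label{vdef}
v_z(A)\ =\ \int_{\R^{m+1}}A\,e^{-Q_z}\,dx\ =\ \frac{(l-1)!}{D}\int_{\mathbb S^m}\frac A{Q_z^l}\,d\sigma .
\end{equation}
This is holomorphic near the strip. Differentiation and integration by parts give
\begin{subequations}\label{rules}
\begin{eqnarray}
\frac d{dz}v_z(A)&=&-v_z(\dot QA),\label{diff}\\
v_z(B\,\partial_iQ_z)&=&v_z(\partial_iB).\label{rel}
\end{eqnarray}
\end{subequations}
In (\ref{rel}), $B$ is a form of degree $lD-m$, so that $B\,\partial_iQ_z\in\mathcal S_{l+1}$ and $\partial_iB\in\mathcal S_l$. Let $v(z)$ be the restriction of $v_z$ to $\mathcal S$. By (\ref{vdef}) and (\ref{diff}),
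\begin{equation}\label{vbound}
|v(z)|,\ |v'(z)|\ \le\ 2^{W^{O(1)}}\quad\mbox{in the strip.}
\end{equation}
The integral we want is $D\,v_0(P)$. After increasing $p$ by $\tau+\lceil\log_2(D\nu)\rceil$, it is enough to approximate $v(0)$ within $2^{-p}$. At the other end of the pencil,
\begin{equation}\label{start}
v_1(x^\alpha)\ =\ \prod_i\frac2D\,\Gamma\!\left(\frac{\alpha_i+1}D\right)\ \mbox{ if all $\alpha_i$ are even,}\qquad v_1(x^\alpha)=0\ \mbox{ otherwise.}
\end{equation}

A monomial $\mu\in\mathcal S_{m+1}$ has degree $(m+1)(D-1)$, so it is divisible by $x_i^{D-1}$ for some $i$; fix one such $i$ for each $\mu$. Let $E(z)$ be the matrix of the linear map $\mu\mapsto\mu\,\partial_iQ_z/(Dx_i^{D-1})$ on $\mathcal S_{m+1}$ (Macaulay's matrix), and let $\Delta(z)=\det E(z)$. Then $E(z)$ is affine in $z$, $E(1)=I$, and $\deg\Delta\le\nu$. If $\Delta(z)\ne0$, then $E(z)^{-1}$ expresses every element of $\mathcal S_{m+1}$ as $\sum_iB_i\,\partial_iQ_z$. Hence (\ref{rules}) yields a closed system
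\begin{equation}\label{ode}
\Delta(z)\,v'(z)\ =\ C(z)\,v(z),
\end{equation}
where $\Delta$ and the polynomial matrix $C$ are computable in time $W^{O(1)}$.

We have no useful bound for arbitrary solutions of (\ref{ode}). We will bound those that start in the subspace
$$\cL_z\ =\ \{\,u\in\mathcal S^*\ :\ u(B\,\partial_iQ_z)=u(\partial_iB)\ \mbox{ for all $i$ and all $B$ of degree $lD-m$, $1\le l<m$}\,\},$$
which contains $v(z)$. First we choose a path.

\begin{LE}\label{path}
In time $W^{O(1)}$ one can compute points $z_0=1,z_1,\ldots,z_J\in\Q(\ii)$ in the strip, with $|z_j-1|\le1$, and rationals $0<r_j\le1/2$, such that {\bf(i)} $|z_{j+1}-z_j|\le r_j$, {\bf(ii)} $\Delta$ has no zero in the disc $|z-z_j|<4r_j$, and {\bf(iii)} $|v(z_J)-v(0)|\le2^{-p-1}$.
\end{LE}
\noindent {\em Proof.} The sectors
$$\left\{z\ :\ \re z>0,\ \ \left|\frac{\im z}{\re z}-\frac h{2\nu}\right|<\frac1{4\nu}\right\},\qquad h=0,1,\ldots,2\nu,$$
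are disjoint, as are their mirror images under $z\mapsto1-\bar z$. Since $\Delta$ has at most $\nu$ zeros, for some $h$ neither the sector nor its image contains a zero. We find such an $h$ by Fact \ref{signs}, in two real variables.

Let $\omega=1+\ii h/(2\nu)$, $\alpha=1/(64\nu)$ and $t_l=(1-\alpha)^l/2$. Choose $M=W^{O(1)}$ so large that $8t_M(1+\norm{E'})<1$ and $|v(t_M\omega)-v(0)|\le2^{-p-1}$; the latter is possible by (\ref{vbound}). The path is
$$1,\quad1-t_M\bar\omega,\quad\ldots,\quad1-t_1\bar\omega,\quad1-t_0\bar\omega=t_0\omega,\quad t_1\omega,\quad\ldots,\quad t_M\omega .$$
Take the radius $2t_M$ at the first point, and the radius $2\alpha t_l$ at $t_l\omega$ and at $1-t_l\bar\omega$. Then (i) holds because $|\omega|\le\sqrt2$. At the first point (ii) holds because $E(z)=I+(z-1)E'$. If $|z-t_l\omega|<8\alpha t_l$, then $\im z/\re z$ differs from $h/(2\nu)$ by less than $8\sqrt2\alpha/(1-8\alpha)<1/(4\nu)$. So the remaining discs lie in the chosen sector or its mirror image. \QED\\

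In particular $J$, the bit sizes of the $z_j$, and the numbers $\log(1/r_j)$ are all $W^{O(1)}$.

We now recall what we need from Hodge theory. Call a complex form $F$ of degree $D$ {\em smooth} if its partial derivatives have no common zero other than the origin. They generate the {\em Jacobian ideal}. Let $X_F\subset\mathbb P^m$ be the hypersurface $F=0$. Let $H_F$ be the primitive part of $H^{m-1}(X_F,\C)$, with its nondegenerate cup product pairing $\langle\cdot,\cdot\rangle$. In the {\em Hodge norm} the summands $H^{a,b}$ of $H_F$ are orthogonal, and $\norm\eta^2=|\langle\eta,\bar\eta\rangle|$ on each summand. One has $\norm\eta=\max\{|\langle\eta,\gamma\rangle|:\norm\gamma=1\}$. For $A\in\mathcal S_l$ put
$$[A]_F\ =\ (l-1)!\ \mathrm{Res}\,\frac{A\,\Omega}{F^l}\ \in\ H_F,\qquad\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_m .$$
In a holomorphic family of smooth forms over a polydisc, a class in one fiber extends uniquely to a {\em flat} (locally constant) family of classes.

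\begin{FA}[{(a), (b): \cite{griffiths}; (c): \cite{CG}; (d): Griffiths, see \cite{CMP}}]\label{hodge}
\ 
\begin{itemize}
\item[(a)] $[B\,\partial_iF]_F=[\partial_iB]_F$. If $F$ depends holomorphically on $t$ and $\gamma$ is flat, then $\langle[A]_F,\gamma\rangle$ is holomorphic, with derivative $-\langle[A\,\partial_tF]_F,\gamma\rangle$.
\item[(b)] If the monomials $A_1,A_2,\ldots$ form a basis of $\mathcal S$ modulo the Jacobian ideal, then the classes $[A_i]_F$ form a basis of $H_F$. In particular $\dim H_F\le\nu$.
\item[(c)] Let $A\in\mathcal S_l$ and $B\in\mathcal S_{l'}$. Then $\langle[A]_F,[B]_F\rangle$ is zero if $l+l'<m+1$, and equals $c_l\,\rho(AB)$ if $l+l'=m+1$. Here $|c_l|=(2\pi)^{m-1}D$, and $\rho$ is the unique linear functional on forms of degree $(m+1)(D-2)$ that vanishes on the Jacobian ideal and takes the value $(D-1)^{m+1}$ on the Hessian determinant of $F$.
\item[(d)] In a one-parameter family, the flat connection equals $\nabla+\theta\,dt+\theta^*d\bar t$. Here $\nabla$ is the Chern connection of the Hodge metric on $\bigoplus H^{a,b}$, and $\theta$ is a holomorphic endomorphism sending $H^{a,b}$ to $H^{a-1,b+1}$. The curvature of $\nabla$ is $(\theta^*\theta-\theta\theta^*)\,dt\wedge d\bar t$.
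\end{itemize}
\end{FA}

Of the constant in (c) we use only that $|c_l|\ge2^{-D^{O(m)}}$, so conventions about factors of $2\pi$ do not matter. The next lemma is the estimate of \cite{GS} with an explicit constant. The argument is a known one; compare \cite{simpson} and \cite{SS}.

\begin{LE}\label{growth}
Let $F_t$, $|t|<1$, be a holomorphic family of smooth forms, and let $\gamma$ be flat. Then $\norm\gamma_t\le e^{2m\sqrt\nu}\norm\gamma_0$ for $|t|\le1/2$.
\end{LE}
\noindent {\em Proof.} We use the Hilbert--Schmidt norm on endomorphisms. Put $R=\theta^*\theta-\theta\theta^*$. The bundle of endomorphisms has curvature $[R,\cdot\,]\,dt\wedge d\bar t$, and $\theta$ is a holomorphic section of it. So wherever $\theta\ne0$,
$$\partial_t\partial_{\bar t}\log\norm\theta^2\ \ge\ -\frac{\tr([R,\theta]\theta^*)}{\norm\theta^2}\ =\ \frac{\norm R^2}{\norm\theta^2}.$$
Let $Y$ act on $H^{a,b}$ as multiplication by $a$. Then $\theta Y-Y\theta=\theta$, and hence $\norm\theta^2=\tr(RY)\le m\sqrt\nu\,\norm R$. Thus $u=\norm\theta^2/(m^2\nu)$ satisfies $\partial_t\partial_{\bar t}\log u\ge u$ where it is positive. The Ahlfors--Schwarz lemma gives $u\le2/(1-|t|^2)^2$, so $\norm\theta\le2m\sqrt\nu$ for $|t|\le1/2$. Finally, $\nabla$ preserves the metric and $\nabla\gamma=-\theta\gamma\,dt-\theta^*\gamma\,d\bar t$. For $\gamma\ne0$ this gives $|d\log\norm\gamma_t|\le2\norm\theta\,|dt|$. Integrate along a radius. \QED\\

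This bound does not depend on how close the forms are to being singular. That enters only when we compare the Hodge norm with coordinates. For $0<\delta\le1$, call $F$ {\em $\delta$-smooth} if $\max_j|\partial_jF(x)|\ge\delta$ for all $x\in\C^{m+1}$ with $\max_i|x_i|=1$.

\begin{LE}\label{upper}
If $F$ is $\delta$-smooth, then $\norm{[A]_F}\le(2/\delta)^{D^{O(m)}}$ for every monomial $A\in\mathcal S$.
\end{LE}
\noindent {\em Proof.} Suppose first that $A\in\mathcal S_1$. Then $[A]_F$ is represented by a holomorphic form $\eta$, and its squared norm is $\int_{X_F}|\eta\wedge\bar\eta|$. Each point of $X_F$ has coordinates of modulus at most $1$, with $x_i=1$ for some $i$. By Euler's identity, $|\partial_jF|\ge\delta/m$ at that point for some $j\ne i$. On the part of $X_F$ where this holds for a given pair $(i,j)$, the form $\eta$ is $\pm A/\partial_jF$ times the wedge product of the differentials of the other $m-1$ coordinates. These coordinates map that part at most $D$-to-one into the unit polydisc. Therefore
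\begin{equation}\label{ltwo}
\norm{[A]_F}^2\ \le\ m(m+1)\,D\,(2\pi)^{m-1}(m/\delta)^2 .
\end{equation}

Now let $A\in\mathcal S_l$. Write $A=A_0\mu_1\cdots\mu_{l-1}$, with monomials $A_0\in\mathcal S_1$ and $\mu_j$ of degree $D$. Put $\epsilon=\delta/(4mD)$. If all $|a_j|<2\epsilon$, the form $F_a=F+\sum_ja_j\mu_j$ is $(\delta/2)$-smooth. Let $\gamma$ be flat, of norm $1$ at $a=0$, and consider the holomorphic function $g(a)=\langle[A_0]_{F_a},\gamma\rangle$. If all $|a_j|\le\epsilon$, then Lemma \ref{growth}, applied to $t\mapsto F_{2ta}$, shows that $\norm\gamma_a\le e^{2m\sqrt\nu}$. With (\ref{ltwo}) this gives $|g(a)|\le(2/\delta)^{D^{O(m)}}$. By Fact \ref{hodge}(a),
$$\partial_{a_1}\cdots\partial_{a_{l-1}}g(0)\ =\ \pm\langle[A]_F,\gamma\rangle .$$
Cauchy's estimate bounds this derivative at the cost of a factor $\epsilon^{1-l}$. Now maximize over $\gamma$. \QED

\begin{LE}\label{stable}
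There is an absolute constant $c$ such that $K=2^{W^c}$ has the following property. For every $j$, each solution $u(z)$ of (\ref{ode}) with $u(z_j)\in\cL_{z_j}$ satisfies
$$|u(z)|\ \le\ K\,|u(z_j)|\qquad\mbox{for }|z-z_j|\le2r_j .$$
\end{LE}
\noindent {\em Proof.} If $\Delta(z)\ne0$, then every $x_i^{(m+1)(D-1)}$ lies in the Jacobian ideal of $Q_z$. So $Q_z$ is smooth on the disc $|z-z_j|<4r_j$. Let $|z-z_j|\le2r_j$. Each zero $\zeta$ of $\Delta$ satisfies $|z-\zeta|\ge2r_j$ and $|1-\zeta|\le|z-\zeta|+2$. Since $\Delta(1)=1$,
$$|\Delta(z)|\ =\ \prod_\zeta\frac{|z-\zeta|}{|1-\zeta|}\ \ge\ \left(\frac{r_j}{1+r_j}\right)^\nu\ \ge\ 2^{-W^{O(1)}} .$$
By Cramer's rule, each $x_i^{(m+1)(D-1)}$ is then a combination of the partial derivatives of $Q_z$ whose multipliers have coefficients at most $2^{W^{O(1)}}$. Evaluating at a point whose largest coordinate is $x_i$ shows that $Q_z$ is $\delta$-smooth with $\delta=2^{-W^{O(1)}}$. Lemma \ref{upper} gives
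\begin{equation}\label{kone}
\norm{[A]_{Q_z}}\ \le\ K_1=2^{W^{O(1)}}\qquad\mbox{for all monomials $A\in\mathcal S$ and $|z-z_j|\le2r_j$.}
\end{equation}

Put $F=Q_{z_j}$, choose monomials $A_i$ as in Fact \ref{hodge}(b), and let $G$ be the matrix of pairings $\langle[A_i]_F,[A_{i'}]_F\rangle$. It is nonsingular, and its entries have modulus at most $K_1^2$. By Fact \ref{hodge}(c) it is block anti-triangular. So $\det G$ is, up to sign, a product of at most $\nu$ constants $c_l$ and of determinants whose entries are values of $\rho$ on monomials. Those values are the unique solution of a linear system over $\Q(\ii)$ of bit size $W^{O(1)}$. The determinants are therefore nonzero elements of $\Q(\ii)$ of bit size $W^{O(1)}$. It follows that $|\det G|\ge2^{-W^{O(1)}}$, and so $\norm{G^{-1}}\le2^{W^{O(1)}}$.

Solving a linear system with matrix $G$, we obtain a combination $\gamma$ of the classes $[A_i]_F$ such that
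$$\langle[A_i]_F,\gamma\rangle=u(z_j)(A_i)\ \mbox{ for all $i$},\qquad\norm\gamma_{z_j}\le2^{W^{O(1)}}|u(z_j)| .$$
The functionals $u(z_j)$ and $A\mapsto\langle[A]_F,\gamma\rangle$ both lie in $\cL_{z_j}$. The relations defining $\cL_{z_j}$ reduce any element of $\mathcal S$, one degree at a time, to a combination of the $A_i$. (The Jacobian ideal meets $\mathcal S_1$ only in zero.) Hence the two functionals are equal.

Extend $\gamma$ flatly over the disc of radius $4r_j$. By Fact \ref{hodge}(a), the functionals $A\mapsto\langle[A]_{Q_z},\gamma\rangle$ obey both rules (\ref{rules}), and so they solve (\ref{ode}). By uniqueness they equal $u(z)$. For $|z-z_j|\le2r_j$, (\ref{kone}) and Lemma \ref{growth} now give
$$|u(z)|\ \le\ \sqrt\nu\,K_1\,e^{2m\sqrt\nu}\,\norm\gamma_{z_j}\ \le\ 2^{W^{O(1)}}|u(z_j)|.\quad\QED$$

We take $c$ to be an integer large enough that $K$ also bounds $|v(z)|$ in (\ref{vbound}). The following algorithm approximates $v(z_0),\ldots,v(z_J)$ in turn.

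\begin{center}
{\bf Algorithm V}\vspace*{5pt}\\
\fbox{
\begin{minipage}{0.9\linewidth}
\noindent {\bf Setup.} Compute the system (\ref{ode}) and the path of Lemma \ref{path}. Set $\ell=p+1+(J+1)\log_2(4K)$.\\

\noindent {\bf Initialization.} Use (\ref{start}) to find a rational vector within $2^{-\ell}$ of $v(1)$. Let $w_0$ be its orthogonal projection onto $\cL_1$. Set $j=0$.\\

\noindent {\bf Step 1.} Compute the Taylor polynomial of degree $\ell$, at $z_j$, of the solution of (\ref{ode}) that takes the value $w_j$ at $z_j$. Evaluate it at $z_{j+1}$.\\

\noindent {\bf Step 2.} Round the result to $\ell+O(\log\nu)$ binary places, with an error of norm at most $2^{-\ell}$. Let $w_{j+1}$ be the orthogonal projection of the rounded vector onto $\cL_{z_{j+1}}$, computed exactly over $\Q(\ii)$.\\

\noindent {\bf Step 3.} Set $j\leftarrow j+1$. {\bf If} $j<J$, {\bf go to Step 1}. {\bf Otherwise} output $w_J$ and {\bf stop}.
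\end{minipage}
}
\end{center}

\begin{LE}\label{correct}
For every $j$, the error $e_j=|w_j-v(z_j)|$ is at most $(4K)^{j+1}2^{-\ell}$. Consequently $|w_J-v(0)|\le2^{-p}$.
\end{LE}
\noindent {\em Proof.} Since $v(z_j)\in\cL_{z_j}$, the projections do not increase the error. In particular $e_0\le2^{-\ell}$. Let $u$ be the solution used in Step 1. Lemma \ref{stable} applies both to $u$ and to the solution with initial value $w_j-v(z_j)$. The segment from $z_j$ to $z_{j+1}$ lies in the strip, so along it the latter solution equals $u-v$. Thus $|u(z_{j+1})-v(z_{j+1})|\le Ke_j$. By Cauchy's estimate on the disc of radius $2r_j$, truncating the Taylor series of $u$ causes an error of at most $K|w_j|2^{-\ell}$. Hence
$$e_{j+1}\ \le\ Ke_j+K(K+e_j)2^{-\ell}+2^{-\ell}\ \le\ 2Ke_j+2K^22^{-\ell}.$$
The first claim follows by induction. It gives $e_J\le2^{-p-1}$, and Lemma \ref{path}(iii) gives the second claim. \QED

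\begin{LE}\label{fast}
Algorithm V runs in time $W^{O(1)}$.
\end{LE}
\noindent {\em Proof.} Both $J$ and $\ell$ are $W^{O(1)}$. The values (\ref{start}) are computed in this time by the usual series. In Step 1, the $i$-th derivative of the solution $u$ is $C_iu/\Delta^i$, where
$$C_0=I,\qquad C_{i+1}=\Delta C_i'-i\Delta'C_i+C_iC .$$
After clearing the denominators in (\ref{ode}), each use of this recurrence adds $W^{O(1)}$ to the degrees and bit sizes. So $C_0,\ldots,C_\ell$ are computable in time $W^{O(1)}$. The estimates in the proof of Lemma \ref{correct} show that the rounded vector in Step 2 has norm at most $K+1$. Thus it and its projection have bit size $W^{O(1)}$, uniformly in $j$. \QED\\

\noindent Lemmas \ref{correct} and \ref{fast} prove Theorem \ref{rational}, and with it the additive forms of Theorems \ref{main} and \ref{general}.

\subsection{Computing relative estimates and explicit samples}\label{explicit}

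To obtain relative estimates we need a lower bound on nonzero volumes. For quadratics we use the following consequence of \cite[Theorem 1.2]{GP}: if $k$ quadratic equations in $n$ variables, with $\tau$-bit integer coefficients, have a real solution, then they have one whose coordinates are roots of nonzero integer polynomials of degree $(n+k)^{O(k)}$ and bit size $(n+k)^{O(k)}\tau$.

\begin{LE}\label{gap}
Let $S$ be of type $(n,s,d,\tau)$, with $\vol S>0$. Then $\vol S\ge2^{-U}$ for some $U=(nsd)^{O(n)}\tau$. If $d=2$ and $s=k$, the same holds with $U=(n+k)^{O(k)}\tau$.
\end{LE}
\noindent {\em Proof.} Some realized vector $\xi\in\{-1,1\}^s$ satisfies the formula for $S$. It suffices to find a point realizing $\xi$, of norm at most $2^{U'}$, at which all the polynomials have modulus at least $2^{-U'}$, with $U'$ of the stated order. Bounding the gradients then gives a ball in $S$ of the required volume. In general such a point is supplied by Fact \ref{signs}. In the quadratic case we add squared slack variables, as in \cite{bienstock}, and consider
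$$\xi_i\,q_i(x)=u_i^2,\qquad u_iw_i=1,\qquad1\le i\le k .$$
This system is feasible. By the result just quoted, it has a solution whose coordinates have modulus at most $2^{(n+k)^{O(k)}\tau}$. At that solution $|q_i(x)|=w_i^{-2}$. \QED\\

\noindent {\em Proof of Theorems \ref{main} and \ref{general}.} Compute a $(U+p+2)$-estimate $V$ of $\vol S$. If $V<2^{-U-1}$, the volume is zero and we output $0$. Otherwise $V$ is a relative $p$-estimate. The time bounds are unchanged, because the precision enters them with an absolute exponent. \QED

\begin{CO}\label{gauss}
Let $S$ be as in Theorem \ref{main}, but possibly unbounded. A $p$-estimate of its standard Gaussian measure can be computed in time $(n+k+p)^{O(k)}\tau^{O(1)}$.
\end{CO}
\noindent {\em Proof.} Choose an integer $R=O(\sqrt{n+p})$ so that the measure of $\{\norm x>R\}$ is at most $2^{-p-1}$. Expand $e^{-\norm x^2/2}$ in powers of $R^2-\norm x^2$, and recall that a ball of radius $r$ in $\R^{2l}$ has volume $\pi^lr^{2l}/l!$. The measure of $S\cap\{\norm x\le R\}$ is then
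$$(2\pi)^{-n/2}e^{-R^2/2}\sum_{l\ge0}(2\pi)^{-l}\,\vol\{(x,y)\in S\times\R^{2l}\,:\,\norm x^2+\norm y^2\le R^2\}.$$
The $l$-th term is at most $(2R)^n(R^2/2)^l/l!$, so $(n+p)^{O(1)}$ terms suffice. Each involves $k+1$ quadratics. \QED\\

Finally we produce random points. As in Algorithm C of \cite{bienstock}, we substitute a rational value for one coordinate at a time, so the number of constraints does not accumulate.

\begin{CO}\label{sample}
Let $S$ be as in Theorem \ref{main}, with $\vol S>0$. In expected time $(n+k)^{O(k)}(\tau+p)^{O(1)}$ one can choose an integer $b\ge p$ and generate a point whose law is within total variation distance $2^{-p}$ of the uniform law on $S\cap2^{-b}\Z^n$.
\end{CO}
\noindent {\em Proof.} After a dyadic scaling and translation, assume $S\subseteq[0,1)^n$. Let $\delta$ be a small power of two, and let $\mathcal G=\delta\Z\cap[0,1)$. On any line parallel to an axis, the indicator of $S$ is locally constant outside at most $2k$ points. Consider a slice of the cube obtained by fixing some coordinates, and round the others down to $\mathcal G$, one at a time. This changes the indicator on a subset of the slice of measure at most $2kn\delta$. In particular $V_\delta=\delta^n|S\cap\mathcal G^n|\ge\vol S-2kn\delta$.

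Suppose that the first $j-1$ coordinates $u\in\mathcal G^{j-1}$ have been chosen. For $t\in\mathcal G$, let $a_u(t)$ be $\delta^{n-j+1}$ times the number of points of $S\cap\mathcal G^n$ that begin with $(u,t)$. Let $B_u(t)$ be the volume of the part of the slice of $S$ over $u$ on which $x_j<t$. The rounding bound gives
$$\sum_{t\in\mathcal G}|B_u(t+\delta)-B_u(t)-a_u(t)|\ \le\ 2kn\delta .$$
Theorem \ref{main}, with $k+1$ quadratics, lets us evaluate a function $\tilde B_u(t)$ that is within $\delta^2/4$ of $B_u(t)+\delta t$ and takes values in $(\delta^2/8)\Z$. Its increments are positive, and they are within $(2kn+2)\delta$ of $a_u$ in the $\ell_1$ norm. We draw $x_j\in\mathcal G$ with probability proportional to these increments. By binary search this takes $O(\log\delta^{-1})$ evaluations.

If $a_u\ne0$, the law of $x_j$ is within total variation distance $(2kn+2)\delta/\norm{a_u}_1$ of the correct conditional law. Under the uniform law, the prefix $u$ has probability $\delta^{j-1}\norm{a_u}_1/V_\delta$, and there are $\delta^{1-j}$ prefixes. Summing over $u$ and $j$ bounds the total error by $n(2kn+2)\delta/V_\delta$. By Lemma \ref{gap} this is at most $2^{-p}$ for a choice of $\delta$ with $\log_2\delta^{-1}=p+(n+k)^{O(k)}\tau$. \QED

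\begin{thebibliography}{99}
\small
\bibitem{barvinok} A. Barvinok, Feasibility testing for systems of real quadratic equations, {\em Discrete Comput. Geom.} 10 (1993).
\bibitem{basu} S. Basu, Algorithms in real algebraic geometry: a survey, arXiv:1409.1534.
\bibitem{BPaR} S. Basu, D. V. Pasechnik and M.-F. Roy, Computing the Betti numbers of semi-algebraic sets defined by partly quadratic systems of polynomials, arXiv:0806.3911.
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, {\em Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem{BKR} M. Ben-Or, D. Kozen and J. Reif, The complexity of elementary algebra and geometry, {\em J. Comput. System Sci.} 32 (1986).
\bibitem{bienstock} D. Bienstock, A note on polynomial solvability of the CDT problem, {\em SIAM J. Optim.} 26 (2016).
\bibitem{BLS} A. Bostan, P. Lairez and B. Salvy, Creative telescoping for rational functions using the Griffiths--Dwork method, {\em Proc. ISSAC}, 2013.
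\bibitem{CG} J. Carlson and P. Griffiths, Infinitesimal variations of Hodge structure and the global Torelli problem, in {\em Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers}, Sijthoff and Noordhoff, 1980.
\bibitem{CMP} J. Carlson, S. M\"uller-Stach and C. Peters, {\em Period Mappings and Period Domains}, 2nd ed., Cambridge University Press, 2017.
\bibitem{chud} D. V. Chudnovsky and G. V. Chudnovsky, Computer algebra in the service of mathematical physics and number theory, in {\em Computers in Mathematics}, Dekker, 1990.
\bibitem{DDS} A. De, I. Diakonikolas and R. Servedio, Deterministic approximate counting for juntas of degree-2 polynomial threshold functions, {\em Proc. CCC}, 2014.
\bibitem{DF} M. Dyer and A. Frieze, On the complexity of computing the volume of a polyhedron, {\em SIAM J. Comput.} 17 (1988).
\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, {\em J. ACM} 38 (1991).
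\bibitem{griffiths} P. Griffiths, On the periods of certain rational integrals I, II, {\em Ann. of Math.} 90 (1969).
\bibitem{GS} P. Griffiths and W. Schmid, Locally homogeneous complex manifolds, {\em Acta Math.} 123 (1969).
\bibitem{GP} D. Grigoriev and D. V. Pasechnik, Polynomial-time computing over quadratic maps I: sampling in real algebraic sets, {\em Comput. Complexity} 14 (2005).
\bibitem{HLS} D. Henrion, J. B. Lasserre and C. Savorgnan, Approximate volume and integration for basic semialgebraic sets, {\em SIAM Rev.} 51 (2009).
\bibitem{imhof} J. P. Imhof, Computing the distribution of quadratic forms in normal variables, {\em Biometrika} 48 (1961).
\bibitem{koiran} P. Koiran, Approximating the volume of definable sets, {\em Proc. FOCS}, 1995.
\bibitem{LMS} P. Lairez, M. Mezzarobba and M. Safey El Din, Computing the volume of compact semi-algebraic sets, {\em Proc. ISSAC}, 2019.
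\bibitem{lauder} A. Lauder, Counting solutions to equations in many variables over finite fields, {\em Found. Comput. Math.} 4 (2004).
\bibitem{newman} D. J. Newman, Rational approximation to $|x|$, {\em Michigan Math. J.} 11 (1964).
\bibitem{SS} C. Sabbah and C. Schnell, Degenerating complex variations of Hodge structure in dimension one, arXiv preprint, 2022.
\bibitem{sertoz} E. C. Sert\"oz, Computing periods of hypersurfaces, {\em Math. Comp.} 88 (2019).
\bibitem{shephard} N. Shephard, From characteristic function to distribution function: a simple framework for the theory, {\em Econometric Theory} 7 (1991).
\bibitem{simpson} C. Simpson, Harmonic bundles on noncompact curves, {\em J. Amer. Math. Soc.} 3 (1990).
\bibitem{stenger} F. Stenger, {\em Numerical Methods Based on Sinc and Analytic Functions}, Springer, 1993.
\end{thebibliography}

\end{document}
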